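\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Pro}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Nm}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

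\title[Symmetric matrices with dependent entries]{Random symmetric matrices with dependent entries are non-singular, at the optimal exponential rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q_n$ be a random symmetric $n$ by $n$ matrix with entries in a fixed finite set of complex numbers. We do not assume independence. We ask only that each entry above the diagonal take any given value with probability at most $\rho<1$ when all other entries are known. We prove that $Q_n$ is singular with probability at most $(\rho+o(1))^n$, and that for fixed $r$ it has corank at least $r$ with probability at most $(\rho+o(1))^{rn}$. Both rates are optimal, and the statement is false if the set of values is unrestricted. The proof uses heights of minors and a Littlewood--Offord type theorem for lattices containing the columns of the matrix.
\end{abstract}

\maketitle

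\section{Introduction}

Let $Q_n=(\xi_{ij})$ be a random symmetric $n$ by $n$ matrix. In the simplest model the entries $\xi_{ij}$, $i\le j$, are independent and uniform on $\{0,1\}$ or on $\{-1,1\}$. Costello, Tao and Vu \cite{CTV} proved that $Q_n$ is then singular with probability $O(n^{-1/8+\delta})$. Their bound holds whenever the entries are independent and those above the diagonal have the \emph{$\rho$-property}, meaning that no atom has mass above a fixed $\rho<1$. They also predicted a positive answer to

\begin{question}\label{q:half}
In the simplest model, is $Q_n$ singular with probability $(1/2+o(1))^n$?
\end{question}

The bound of \cite{CTV} was lowered in a series of papers, among them \cite{Ng,Ver,FJ,CMMM}, until Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} reached $e^{-cn}$. Question \ref{q:half} was settled in a recent preprint of OpenAI \cite{OAI1}. The companion preprint \cite{OAI2} finds the rate for biased signs, and Shen \cite{Shen} has announced an extension to laws with finite complex support. For arbitrary independent real entries with the $\rho$-property, Liang, Yu and Yu \cite{LYY} proved the bound $2e^{-c(\rho)n}$.

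All of these results require independent entries. Particular dependent models, such as random regular graphs \cite{SWYY}, have been handled by methods adapted to them. The $\rho$-property, however, has a natural form which makes sense for any joint law.

\begin{definition}
The matrix $Q_n$ has the \emph{conditional $\rho$-property} if, for all $i<j$, the conditional law of $\xi_{ij}$ given all other entries on and above the diagonal has, with probability one, no atom of mass greater than $\rho$.
\end{definition}

For two-valued entries this is the finite energy condition of statistical mechanics. It holds, for example, in exponential random graph models at every temperature (see Section \ref{sec:general}). The diagonal need not be random.

\begin{question}\label{q:dep}
Does the conditional $\rho$-property make $Q_n$ non-singular with probability tending to one? If so, at what rate?
\end{question}

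We know of no earlier result in this generality, even for entries $0$ and $1$. One difficulty is that the Littlewood--Offord inequality fails. If $n$ is even and $z\in\{0,1\}^n$ has probability proportional to $\exp(-|\sum_i z_i-n/2|)$, then each $z_i$ stays uniformly non-degenerate given the others, and yet $\sum_i z_i=n/2$ with probability bounded away from zero. Decoupling and the factorization of characteristic functions are also lost.

We answer Question \ref{q:dep} for every finite set of values, with the best possible rate.

\begin{theorem}\label{thm:main}
Fix a finite set $\Omega\subset\C$ and $0<\rho<1$. If $Q_n$ has entries in $\Omega$ and has the conditional $\rho$-property, then
\[
\Pro(Q_n\text{ is singular})\le(\rho+o(1))^n .
\]
The term $o(1)$ depends only on $n$, $\Omega$ and $\rho$, and not on the law of $Q_n$.
\end{theorem}

The case of independent uniform signs is the upper bound of \cite{OAI1}, which we do not use.

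\begin{remark}\label{rem:sharp}
The hypothesis forces $\rho\ge1/|\Omega|$, and the rate is attained for every such pair $(\Omega,\rho)$. Take the entries independent and uniform, except that for $j\ge3$ the entry $\xi_{2j}$ equals $\xi_{1j}$ with probability $\rho$ and is otherwise uniform on the remaining values. The conditional $\rho$-property holds, and the first two rows agree with probability $|\Omega|^{-2}\rho^{n-2}$.
\end{remark}

\begin{remark}\label{rem:gram}
Some restriction on the values is necessary. Let $Q_n$, $n\ge3$, be the Gram matrix of independent uniform unit vectors $u_1,\dots,u_n\in\R^{n-1}$. It is always singular. Reflecting $u_i$ in the hyperplane spanned by the $u_l$, $l\ne i,j$, is a measure-preserving involution which changes $\xi_{ij}$ with probability one and fixes all other entries on and above the diagonal. So $Q_n$ has the conditional $\frac12$-property.
\end{remark}

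Section \ref{sec:approach} states the main lemmas and derives Theorem \ref{thm:main} from them. They are proved in Sections \ref{sec:easy}--\ref{sec:hard}, the central estimate being Theorem \ref{thm:strong}. Section \ref{sec:general} treats higher corank and random graphs, and Section \ref{sec:open} lists what remains open.

\medskip
\noindent{\bf Notation.} We take $n$ large throughout. Implied constants, and the constants $c,C>0$, may depend on $\Omega$, $\rho$ and on parameters declared to be fixed. An event is \emph{negligible} if its probability is $O(e^{-Cn})$ for every fixed $C$. We write $\Delta=\Omega-\Omega$ and $\log^+=\max(\log,0)$, and $[A\,|\,x]$ is the matrix $A$ with the column $x$ appended.

\section{The approach and main lemmas}\label{sec:approach}

As in \cite{CTV}, the matrix is built by adding one row and column at a time. In place of the rank we follow the height of the minors of a given order. For an integer matrix this is roughly the logarithm of their size divided by their greatest common divisor. Singularity forces a loss of height of order $n\log n$, and height can be lost only when the new column satisfies a \emph{linear} condition. We show that a large loss before the last $O(1)$ steps is very unlikely, and that in each of the last steps only $e^{o(n)}$ columns can cause one. Each such column has probability about $\rho^n$ at most.

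The closest earlier argument is that of \cite{OAI1}. Following the cokernel along a chain of principal minors, the use of the reverse Minkowski theorem, and a small cover for subspaces of low height (compare Lemma \ref{lem:cover}) all appear there. In that paper the number of columns producing a singular matrix is balanced against an exponential moment of a potential. Here Theorem \ref{thm:strong} makes such a balance unnecessary. Restricting attention to the divisors of an earlier minor is an idea used by Nguyen and Wood \cite{NW}, and our maximal free sets are the dissociated sets of inverse Littlewood--Offord theory \cite{TV}.

The hypothesis on $Q_n$ enters only through the following consequence of the chain rule.
\begin{itemize}
\item[$(*)$] If $E$ is a set of positions above the diagonal, then, given all other entries, the entries in $E$ take any prescribed values with probability at most $\rho^{|E|}$.
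\end{itemize}

The $\Q$-algebra generated by $\Omega$ and the inverses of the non-zero elements of $\Delta$ has a homomorphism to $\overline\Q$, by the Nullstellensatz. This map is injective on $\Omega$ and does not increase ranks. After clearing denominators we may therefore assume that $\Omega$ lies in the ring of integers $\cO$ of a number field $\K$ of degree $D$. For entries $0$ and $1$, or $\pm1$, one simply has $\K=\Q$. Put
\[
\Theta=Dn\log n,\qquad k=\lceil n^{0.9}\rceil,\qquad k_0=\lceil n^{1/2}(\log n)^{1/4}\rceil .
\]

By a \emph{place} $v$ we mean either one of the $D$ embeddings $\sigma:\K\to\C$, with $|a|_\sigma=|\sigma(a)|$, or a non-zero prime ideal $\fp$, with $|a|_\fp=(\Nm\fp)^{-\operatorname{ord}_\fp a}$. The product formula says that $\prod_v|a|_v=1$ for $a\neq0$. For a matrix $M$, let $\|M\|_\sigma$ be the operator norm of $\sigma(M)$, and let $\|M\|_\fp=\max|M_{ij}|_\fp$. An \emph{isometry} at $\sigma$ is a unitary matrix, acting after $\sigma$ has been applied. An isometry at $\fp$ is an invertible matrix over the local ring $\cO_\fp$. If $\wedge^rM$ denotes the matrix of $r$ by $r$ minors, the \emph{height} of order $r\le\rank M$ is
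\[
h_r(M)=\sum_v\log\|{\wedge^r}M\|_v .
\]

\begin{lemma}\label{lem:half}
Let $A_0$ be a principal submatrix of $Q_n$ of rank $m\ge n/2$. Let $A$ be a non-singular principal submatrix of $A_0$ of order $m$, and let $B$ consist of the corresponding $m$ rows of $A_0$. Then $h_m(B)\le\Theta/4+O(n)$.
\end{lemma}

\begin{proof}
We have $A_0=B^TA^{-1}B$, so $\wedge^mA_0=(\wedge^mB)^T(\wedge^mB)/\det A$, where $\wedge^mB$ is a row vector. By the product formula, $h_m(A_0)=2h_m(B)$. The primes contribute at most $0$ to $h_m(A_0)$. At each embedding the squares of the singular values of $A_0$ sum to $O(n^2)$, so the product of the $m$ largest singular values is at most $(Cn)^{n/2}$.
\end{proof}

Minors of slightly smaller order almost always have a larger height than this.

\begin{definition}
Let $C_0$ be a large constant. We call $Q_n$ \emph{typical} if each principal submatrix $A$ of order $m\ge n/2$ satisfies $\corank A<k_0$ and $h_{m-k}(A)\ge\frac D3(m-k)\log n-C_0n$.
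\end{definition}

\begin{lemma}\label{lem:typical}
The event that $Q_n$ is not typical is negligible.
\end{lemma}

\begin{definition}
A \emph{chain} is a sequence $A_j\supset A_{j+1}\supset\dots\supset A_k$ of principal submatrices of $Q_n$, each obtained from the previous one by deleting one index, with $A_k$ of order at least $n-n^{0.95}$. We write $m_s$ for the order of $A_s$, and $x_s\in\Omega^{m_s}$ for the column deleted from $A_{s-1}$, without its diagonal entry. A chain is \emph{proper} if no two consecutive members are singular.
\end{definition}

There are $e^{o(n)}$ choices for the index sets of a chain. In a proper chain each $[A_s\,|\,x_s]$ has rank $m_s$, and hence $\corank A_s\le1$.

\begin{lemma}\label{lem:chain}
If $Q_n$ is typical and singular, then there is a proper chain $A_0\supset\dots\supset A_k$ in which $A_0$ is singular and $A_1,A_2$ are non-singular.
\end{lemma}

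We next measure the height lost in one step. Let $A$ be a symmetric matrix of order $m$ with entries in $\Omega$. By the singular value decomposition and the Smith normal form, at each place there are isometries $P_v,P_v'$ with
\begin{equation}\label{eq:smith}
P_vAP_v'^{\,T}=\diag(d_{1,v},\dots,d_{m,v}),
\end{equation}
where the absolute values $s_{i,v}$ of the $d_{i,v}$ satisfy $s_{1,v}\le\dots\le s_{m,v}$. We fix such a choice for each $A$. As $A$ is symmetric, \eqref{eq:smith} also holds with $P_v$ and $P'_v$ exchanged. Note that $\|{\wedge^{m-t}}A\|_v=\prod_{i>t}s_{i,v}$.

\begin{definition}
Let $1\le t<m$ and $x\in\Omega^m$. The triple $(A,x,t)$ is \emph{admissible} if $\corank A<t$ and $[A\,|\,x]$ has rank $m$. In that case put
\[
a_v=\max\big(s_{t,v},\,|(P_vx)_1|_v,\dots,|(P_vx)_t|_v\big),
\]
define $a'_v$ in the same way from $P'_v$, and define the \emph{defect}
\[
\beta_t(A,x)=\sum_v\log^+(1/a_v)+\sum_v\log^+(1/a'_v).
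\]
For other triples put $\beta_t(A,x)=0$.
\end{definition}

\begin{lemma}\label{lem:growth}
Let $(A,x,t)$ be admissible, and let $A'$ be the symmetric matrix obtained by bordering $A$ with $x$, $x^T$ and any corner entry from $\Omega$. Then
\begin{align}
h_{m-t+1}([A\,|\,x])&\ge h_{m-t}(A)-\beta_t(A,x),\label{eq:grow1}\\
h_{m-t+1}(A')&\ge h_{m-t-1}(A)-\beta_t(A,x)-D\log3.\label{eq:grow2}
\end{align}
\end{lemma}

Inequality \eqref{eq:grow2} is a quantitative form of the fact, used in \cite{CTV}, that a column outside the range of a symmetric matrix raises the rank by two. Lemmas \ref{lem:typical}, \ref{lem:chain} and \ref{lem:growth} are proved in Section \ref{sec:easy}. The last two lemmas bound the defects, and are proved in Section \ref{sec:hard}.

\begin{lemma}\label{lem:tail}
Fix $\eps,C>0$, and let $t_0$ be a sufficiently large constant. For any fixed choice of the index sets of a chain $A_{t_0}\supset\dots\supset A_k$,
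\[
\Pro\Big(\sum_{t_0<s\le k}\beta_{s-1}(A_s,x_s)\ge\eps\Theta\Big)\le e^{-Cn}.
\]
\end{lemma}

\begin{lemma}\label{lem:few}
Fix $\delta,\theta>0$. Outside a negligible event, for every principal submatrix $A$ of order $m\ge n/2$ and every $t\le k$, at most $e^{\delta n}$ vectors $x\in\Omega^m$ satisfy $\beta_t(A,x)\ge\theta\Theta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming the lemmas]
For a chain, write
\[
\eta_s=h_{m_s-s}(A_s)\quad(s\ge1),\qquad b_s=\beta_{s-1}(A_s,x_s)\quad(s\ge2).
\]
If the chain is proper, then $(A_s,x_s,s-1)$ is admissible for $s\ge3$, and also for $s=2$ when $A_2$ is non-singular. For such $s$, \eqref{eq:grow2} reads
\begin{equation}\label{eq:step}
\eta_{s-1}\ge\eta_s-b_s-D\log3 .
\end{equation}

Suppose that $Q_n$ is typical and singular. Take the chain of Lemma \ref{lem:chain} and put $b_1=\beta_1(A_1,x_1)$. By Lemma \ref{lem:half}, \eqref{eq:grow1} and \eqref{eq:step},
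\[
\frac\Theta4+O(n)\ge h_{m_1}([A_1\,|\,x_1])\ge\eta_k-\sum_{s=1}^kb_s-O(k)\ge\Big(\frac13-o(1)\Big)\Theta-\sum_{s=1}^kb_s .
\]
Thus $\sum_sb_s\ge\Theta/15$. Take $t_0$ from Lemma \ref{lem:tail} with $\eps=1/30$ and $C=\log(1/\rho)$. Either $\sum_{s>t_0}b_s\ge\Theta/30$, or $b_s\ge\Theta/(30t_0)$ for some $s\le t_0$.

Fix the index sets of the chain, and fix $\delta>0$. The first alternative has probability at most $\rho^n$. In the second, outside the negligible event of Lemma \ref{lem:few}, the column $x_s$ lies in a set of at most $e^{\delta n}$ vectors determined by $A_s$. By $(*)$ this has probability at most $e^{\delta n}\rho^{m_s}$ for each $s$. A union bound over $s$ and the $e^{o(n)}$ chains, together with Lemma \ref{lem:typical}, gives $\Pro(Q_n\text{ is singular})\le\rho^ne^{\delta n+o(n)}$. Since $\delta$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Lemmas \ref{lem:typical}, \ref{lem:chain} and \ref{lem:growth}}\label{sec:easy}

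We use the restricted invertibility theorem of Bourgain and Tzafriri \cite{BT} in the form given by Spielman and Srivastava (\cite{SS}; see also \cite[Section 3]{MSS}). If $Y$ is a complex $m$ by $k$ matrix with orthonormal columns, then there is a set $J$ of $\lfloor k/4\rfloor$ rows such that the submatrix $Y_J$ formed by these rows satisfies $Y_JY_J^*\succeq\frac{k}{4m}I$.

\begin{proof}[Proof of Lemma \ref{lem:typical}]
There are at most $2^n$ principal submatrices, so it suffices to treat one of them, $A$, of order $m\ge n/2$. Let $J$ be a set of indices. Suppose that two symmetric matrices $A,A'$ agree outside $J\times J$, and that $X,X'$ are $m$ by $|J|$ matrices with $X_J=X'_J=I$. Then
\begin{equation}\label{eq:block}
(A-A')_{JJ}=X'^{\,T}(AX)-(A'X')^TX .
\end{equation}

For a prime $\fp$, let $\mu_\fp$ be the least value of $|a|_\fp$ over $0\ne a\in\Delta$. Suppose that $s_{r,\fp}<\mu_\fp$. The first $r$ columns of $P_\fp'^{\,T}$ have an $r$ by $r$ submatrix, on rows $J$ say, which is invertible over $\cO_\fp$. Multiplying by its inverse, we obtain $X$ with $X_J=I$, $\|X\|_\fp\le1$ and $\|AX\|_\fp<\mu_\fp$. Given $J$ and the entries outside $J\times J$, \eqref{eq:block} shows that at most one block $A_{JJ}$ allows such an $X$. So by $(*)$,
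\begin{equation}\label{eq:prime}
\Pro(s_{r,\fp}<\mu_\fp)\le2^n\rho^{r(r-1)/2}.
\end{equation}

Taking $r=k_0$ and any one prime, we see that $\corank A\ge k_0$ is negligible. If $\corank A<k_0$, then $A$ has a non-zero minor of order $m-k+1$. Its norm is at most $n^{Cn}$ in absolute value, so $s_{k,\fp}=1$ whenever $\Nm\fp>n^{Cn}$. We apply \eqref{eq:prime} with $r=k$ to the $n^{O(n)}$ remaining primes. Outside a negligible event, $s_{k,\fp}\ge\mu_\fp$ for all $\fp$. The primes then contribute at least $n\sum_\fp\log\mu_\fp\ge-C_0n$ to $h_{m-k}(A)$.

It remains to show that $s_{k,\sigma}<n^{1/3}$ is negligible for each embedding $\sigma$. On this event, apply restricted invertibility to the matrix $Y$ of the first $k$ columns of $P_\sigma'^{\,T}$. The matrix $X=YY_J^*(Y_JY_J^*)^{-1}$ satisfies
\[
X_J=I,\qquad\|X\|\le2\sqrt{n/k},\qquad\|\sigma(A)X\|\le2n^{1/3}\sqrt{n/k}.
\]
Fix $J$ and the entries outside $J\times J$. By \eqref{eq:block}, the difference of two blocks which allow such an $X$ has operator norm at most $8n^{4/3}/k$. Its squared Hilbert--Schmidt norm, and hence its number of non-zero entries, is therefore $O(n^{8/3}/k)=O(n^{1.77})$. So there are $\exp(O(n^{1.77}\log n))$ possible blocks. By $(*)$ each has probability at most $\exp(-cn^{1.8})$, and a union bound over $J$ finishes the proof.
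\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:chain}]
We use Jacobi's identity: deleting a set $J$ of indices from a non-singular matrix with inverse $M$ leaves a non-singular matrix if and only if $\det M_{JJ}\ne0$.

A symmetric matrix has a non-singular principal submatrix whose order equals its rank. Let $I$ be the index set of such a submatrix of $Q_n$, and let $M$ be its inverse. Then $n-k_0<|I|<n$. If $M_{aa}\ne0$ for some $a$, choose $i\notin I$ and let $A_0,A_1,A_2$ have the index sets $I\cup\{i\}$, $I$, $I\setminus\{a\}$.

Otherwise, consider the graph on $I$ whose edges are the pairs $ab$ with $M_{ab}\ne0$. If $J$ is an independent set, then the columns of $M$ indexed by $J$ give $|J|$ independent kernel vectors of the principal submatrix on $I\setminus J$. As $Q_n$ is typical, there is no independent set of size $k_0$. By the theorem of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, the Ramsey number $R(3,k_0)$ is $O(k_0^2/\log k_0)=o(n)$. So the graph has a triangle $abc$. The principal minors of $M$ on $\{a\}$, $\{a,b\}$, $\{a,b,c\}$ are $0$, $-M_{ab}^2$ and $2M_{ab}M_{bc}M_{ca}$. Deleting these three sets from $I$ gives $A_0,A_1,A_2$.

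Finally, the inverse of a non-singular symmetric matrix has a non-zero principal minor of order one or two. So from a non-singular matrix we can reach another by deleting one or two indices, and the chain can be continued properly.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
Fix a place and omit it from the notation. Put $y=Px$ and $z=P'x$. The matrix $[\diag(d_i)\,|\,y]$ has minors of order $m-t+1$ equal, up to sign, to $d_t\prod_{l>t}d_l$ and to $y_i\prod_{l>t}d_l$ for $i\le t$. Hence $\|{\wedge^{m-t+1}}[A\,|\,x]\|\ge a\|{\wedge^{m-t}}A\|$, and \eqref{eq:grow1} follows by summing logarithms over all places.

Put $e=t+1$. Apply the isometries to $A'$ and take the Schur complement of the diagonal block with indices $e+1,\dots,m$. The result is
\[
\begin{pmatrix}\diag(d_1,\dots,d_e)&(y_i)_{i\le e}\\(z_i)_{i\le e}^T&b\end{pmatrix}
\]
for some $b$. Let $\mu$ be the largest absolute value of its $2$ by $2$ minors, so that $\|{\wedge^{m-t+1}}A'\|\ge\mu\|{\wedge^{m-t-1}}A\|$. Up to sign, these minors include
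\[
d_td_e,\qquad y_id_e,\ z_id_e\ \ (i\le t),\qquad y_iz_l\ \ (i\ne l,\ i,l\le e),\qquad d_ib-y_iz_i\ \ (i\le e).
\]
Suppose that $|y_iz_i|>\mu$ for some $i\le t$. Since $|y_iz_i||y_ez_e|=|y_iz_e||y_ez_i|\le\mu^2$, we have $|y_ez_e|\le\mu$. Therefore
\[
|y_iz_i|\le\mu+|d_ib|\le\mu+|d_eb|\le2\mu+|y_ez_e|\le3\mu .
\]
At a prime the ultrametric inequality gives $|y_iz_i|\le\mu$ instead. As $|d_t|\le|d_e|$, we conclude that $\mu\ge aa'/3$ at an embedding and $\mu\ge aa'$ at a prime. This gives \eqref{eq:grow2}.
\end{proof}

\section{Littlewood--Offord inequalities for lattices}\label{sec:LO}

Fix an integral basis $\zeta_1=1,\zeta_2,\dots,\zeta_D$ of $\cO$. It identifies $\cO^m$ with $\Z^{Dm}$ and $\K^m$ with $\Q^{Dm}$, and we write $|y|$ for the Euclidean length. In this section $n/2\le m\le n$.

\begin{definition}
A \emph{trap} of order $t\ge1$ is a pair $(U,T)$ of the following kind. The set $U\subset\cO^m$ is an $\cO$-submodule of finite index such that the module $\cO^m/U$ is generated by $t$ elements. The map $T$ has the form $Ty=T_0\sigma(y)$, for an embedding $\sigma$ and a complex $t$ by $m$ matrix $T_0$. We view $U$ as a Euclidean lattice with the norm
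\[
\|y\|^2=|y|^2+|Ty|^2,
\]
and call the logarithm of its covolume the \emph{weight} of the trap. The trap \emph{catches} $x\in\Omega^m$ if $x\in U$ and $|Tx|\le\sqrt n$. It is \emph{full} if the vectors it catches span $\K^m$ over $\K$.
\end{definition}

Thus a trap consists of linear congruences and linear inequalities, and its weight measures their strength. Multiplication by $\zeta_a$ maps $U$ into $U$ and has norm $O(1)$ for $\|\cdot\|$. So in a full trap $U$ contains $Dm$ vectors of norm $O(\sqrt n)$ which are independent over $\Q$.

We prove two bounds on the set of caught vectors. The first is deterministic.

\begin{theorem}\label{thm:weak}
For a full trap of order $t$ and weight $w$, there is a set $X$ of at least $cw/\log n-t$ coordinates such that two caught vectors which agree outside $X$ are equal.
\end{theorem}

\begin{theorem}\label{thm:strong}
Fix $\delta,\theta>0$. Outside a negligible event, the following holds for every principal submatrix $A$ of order $m\ge n/2$. If a full trap of order at most $k$ and weight at least $\theta n\log n$ catches all columns of $A$, then it catches at most $e^{\delta n}$ vectors of $\Omega^m$.
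\end{theorem}

\subsection*{Facts about lattices}
For a Euclidean lattice $G$, let $\det G$ be its covolume in its real span, with $\det\{0\}=1$. For a $\Q$-subspace $V\subset\K^m$, put $\ell(V)=\log\det(V\cap\cO^m)$. Given a trap, put $\ell^*(V)=\log\det(V\cap U)$, computed in the norm $\|\cdot\|$. Then
\begin{equation}\label{eq:lstar}
\ell^*(V)=\ell(V)+\log[V\cap\cO^m:V\cap U]+\tfrac12\sum_i\log(1+\tau_i^2),
\end{equation}
where the $\tau_i$ are the singular values of $T$, as a real linear map, on the real span of $V$. At most $2t$ of them are non-zero. In particular $\ell^*\ge\ell\ge0$. Only finitely many subspaces have $\ell(V)$ below a given bound. We also have the standard inequality (see \cite{Gra})
\begin{equation}\label{eq:submod}
\ell(V+V')+\ell(V\cap V')\le\ell(V)+\ell(V'),
\end{equation}
and the same holds for $\ell^*$.

The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite[Theorem 1.2]{RS} states that if $G$ has rank $N\ge1$ and all its sublattices have determinant at least $1$, then $\sum_{y\in G}\exp(-100\pi(\log N+2)^2|y|^2)\le3/2$. Rescaling, we get the form we need. If $G$ has rank $O(n)$ and $\det G'\ge\gamma^{\rank G'}$ for all sublattices $G'$, then
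\begin{equation}\label{eq:RS}
\#\{y\in G:|y|\le R\}\le\tfrac32\exp\big(O(R^2\gamma^{-2}\log^2n)\big).
\end{equation}

\subsection*{Proof of Theorem \ref{thm:weak}}
Both theorems rest on the fact that many short relations force a small weight.

\begin{lemma}\label{lem:weight}
Fix $L$. Let $(U,T)$ be a full trap of order $t$, let $W$ be a $\K$-subspace of $\K^m$, let $X$ be a set of coordinates, and let $q\le n^L$ be a positive integer. Suppose that for each $i\notin X$ there is a relation
\[
qe_i+z_i=y_i+f_i,\qquad z_i\in\cO^X,\quad y_i\in U,\quad f_i\in\cO^m,
\]
with $|z_i|,\|y_i\|,|f_i|\le n^L$. Suppose also that the $f_i$ span a $\K$-space of dimension at most $r$ modulo $W$. Then the weight of the trap is at most
\[
\ell^*(W)+O_L\big((|X|+t+r)\log n\big).
\]
\end{lemma}

\begin{proof}
For $u\in\cO^{X^c}$ put $z(u)=\sum u_iz_i$, and define $y(u)$ and $f(u)$ likewise. Then $qu+z(u)=y(u)+f(u)$, and the maps $z$, $Ty$, $f$ have norm $n^{O_L(1)}$. Consider the lattices
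\[
G_1=\{u:f(u)\in W\},\quad G_2=\{u\in G_1:f(u)\in U\},\quad G_3=\{u\in G_2:u+z(u)/q\in U\}.
\]

The lattice $G_1$ is primitive in $\cO^{X^c}$, of corank $r'\le Dr$ over $\Z$. Complete a basis of it by $r'$ vectors. Their projections orthogonal to $G_1$ span a parallelepiped of volume $1/\det G_1$. Their images under $f$, together with $W\cap\cO^m$, generate an integer lattice of rank $\dim_\Q W+r'$. Its determinant is at least $1$, and at most $e^{\ell(W)}n^{O_L(r)}/\det G_1$. Hence $\det G_1\le e^{\ell(W)}n^{O_L(r)}$.

Next, $[G_1:G_2]\le[W\cap\cO^m:W\cap U]$. For $u\in G_2$ we have $qu+z(u)\in U$. The condition $z(u)\in q\cO^X$ defines a subgroup of $G_2$ of index at most $q^{D|X|}$. On this subgroup $u+z(u)/q$ represents an element of $\cO^m/U$ killed by $q$, and there are at most $q^{Dt}$ such elements. So $[G_2:G_3]\le q^{D(|X|+t)}$.

The map $u\mapsto u+z(u)/q$ embeds $G_3$ in $U$, and
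\[
\|u+z(u)/q\|^2\le|u|^2+|z(u)|^2+2|Ty(u)|^2+2|Tf(u)|^2 .
\]
The maps $z$ and $Ty$ have real ranks at most $D|X|$ and $2t$. On the span of $G_1$, the $i$th singular value of $Tf$ is at most $n^{O_L(1)}\tau_i$, with $\tau_i$ as in \eqref{eq:lstar} for $V=W$. Since $\det(I+S+S')\le\det(I+S)\det(I+S')$ for positive semidefinite $S,S'$, the embedding multiplies volumes by at most $n^{O_L(|X|+t)}\prod_i(1+\tau_i^2)^{1/2}$.

By \eqref{eq:lstar}, the image of $G_3$ is therefore a sublattice of $U$ with determinant at most $e^{\ell^*(W)}n^{O_L(|X|+t+r)}$. Its corank is at most $D(|X|+r)$. As the trap is full, we can complete it to a sublattice of full rank by vectors of $U$ of norm $O(\sqrt n)$. This gives the stated bound on $\log\det U$.
\end{proof}

Fix a positive integer $q_0$ divisible in $\cO$ by all non-zero elements of $\Delta$.

To prove Theorem \ref{thm:weak}, take a maximal set $X$ such that no non-zero $y\in\Delta^X$ satisfies $y\in U$ and $|Ty|\le2\sqrt n$. Two caught vectors which agree outside $X$ are then equal. For $i\notin X$, maximality gives such a $y$ supported on $X\cup\{i\}$, with $i$th coordinate $a\ne0$. Multiplying it by $q_0/a$ gives a relation as in Lemma \ref{lem:weight}, with $q=q_0$ and $f_i=0$. That lemma, with $L=1$ and $W=0$, yields $w=O((|X|+t)\log n)$. \qed

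\subsection*{Proof of Theorem \ref{thm:strong}}
A trap which catches many vectors has a large subspace $W$ with $\ell^*(W)$ small. We replace $W$ by a member of a short deterministic list. For each member of the list we then find the relations of Lemma \ref{lem:weight}, using the columns of $A$.

\begin{lemma}\label{lem:cover}
There is a family $\mathcal W$ of $e^{o(n^2)}$ $\K$-subspaces of $\K^m$ with the following property. For every $\K$-subspace $W$ with $\ell(W)\le n(\log n)^{1/4}$ there is $W_0\in\mathcal W$ such that $\dim(W_0+W)-\dim W=o(n)$ and $W\cap\Delta^m$ meets only $e^{o(n)}$ cosets of $W_0$. All bounds are uniform in $W$.
\end{lemma}

\begin{proof}
In this proof, dimensions and subspaces other than $W,W_0$ are over $\Q$. Put $\lambda=(\log n)^{1/2}$ and $\kappa=(\log n)^{3/4}$. For a subspace $V$ define
\[
F(V)=\min_{V'\supset V}\big(\ell(V')+2\lambda\dim V'\big),
\]
and fix a subspace $V^+$ minimizing $\ell(V')+\lambda\dim V'$ over $V'\supset V$.

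Start with $V=0$, and adjoin vectors of $W\cap\Delta^m$ one at a time, as long as one of them raises $F(V)$ by at least $\kappa$. Since $0\le F(V)\le\ell(W)+2\lambda Dn=O(\lambda n)$, we stop after $O(\lambda n/\kappa)=o(n)$ steps. So the final $V$ has $e^{o(n^2)}$ possible values as $W$ varies. Let $W_0$ be the $\K$-span of $V^+$, and let $\mathcal W$ be the family of all spaces so obtained.

Compare $V^+$ with $V^+\cap W$, which contains $V$. By minimality and \eqref{eq:submod},
\[
\lambda\big(\dim V^+-\dim(V^+\cap W)\big)\le\ell(V^+\cap W)-\ell(V^+)\le\ell(W).
\]
So $V^+$ has dimension $o(n)$ modulo $W$, and the same holds for $W_0$.

Let $G$ be the projection of $\cO^m$ orthogonal to $V^+$. Its primitive sublattices correspond to the spaces $V'\supset V^+$ and have determinants $e^{\ell(V')-\ell(V^+)}$. By minimality, every sublattice of $G$ of rank $j$ has determinant at least $e^{-\lambda j}$.

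Let $y\in W\cap\Delta^m$. As the process has stopped, there is a space $V_y$ containing $V$ and $y$ with $\ell(V_y)+2\lambda\dim V_y\le F(V)+\kappa$. Put $j=\dim V_y-\dim(V_y\cap V^+)$. Using $V_y\cap V^+$ as a competitor in the definition of $F(V)$, we get
\[
-\lambda j\le\ell(V_y+V^+)-\ell(V^+)\le\ell(V_y)-\ell(V_y\cap V^+)\le\kappa-2\lambda j .
\]
Thus the image of $y$ lies in a primitive sublattice $G_y\subset G$ of rank $j\le\kappa/\lambda=(\log n)^{1/4}$ and determinant at most $e^\kappa$.

Non-zero vectors of $G$ have length at least $e^{-\lambda}$. By Minkowski's second theorem, $G_y$ therefore contains $j$ independent vectors of length at most $j^{j/2}e^{2\kappa}=n^{o(1)}$. By \eqref{eq:RS}, $G$ has $\exp(n^{o(1)})$ vectors of such length, so there are $\exp(n^{o(1)})$ possible lattices $G_y$. By a packing argument each of them has at most $(C\sqrt n\,e^\lambda)^j=\exp(n^{o(1)})$ points of length $O(\sqrt n)$. Hence $W\cap\Delta^m$ meets $\exp(n^{o(1)})$ cosets of $V^+$, and no more cosets of $W_0$.
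\end{proof}

\begin{lemma}\label{lem:relations}
For every fixed $0<\alpha<1$ there is $L$ such that for every fixed $\eps>0$ the following holds with some $c>0$. Let $A$ be the principal submatrix of $Q_n$ on a fixed set of $m$ indices. Let $W_0\subset\K^m$ be a fixed $\K$-subspace containing at least $\alpha n$ vectors of $\Delta^m$ which are independent over $\K$. Then with probability at least $1-e^{-cn^2}$ there are a set $X$ of at most $\eps n$ coordinates, a positive integer $q\le n^L$, and relations
\[
qe_i+z_i=Au_i+f_i\qquad(i\notin X),
\]
where $z_i\in\cO^X$, $u_i\in\cO^m$ and $f_i\in W_0\cap\cO^m$ have length at most $n^L$.
\end{lemma}

\begin{proof}
Put $H=n^{\lceil8/\alpha\rceil}$, and let $\cO_H$ be the set of elements of $\cO$ with all coordinates in $[-H,H]$. Split the indices into $\nu=O(1/\alpha)$ blocks of size at most $\alpha n/4$, and consider one block $J$.

Take a maximal set $R$ of indices outside $J$ such that no non-zero $u\in\cO_H^R$ has $Au\in W_0$. Let $g_1,\dots,g_d$, $d\ge\alpha n$, be the given independent vectors. Consider the sums $Au+\sum_la_lg_l$, where $u\in\cO^R$ and the $a_l\in\cO$ have all their coordinates in $\{1,\dots,H\}$. These sums are distinct and have coordinates $O(nH)$. So $H^{D(|R|+d)}\le(CnH)^{Dm}$, which gives $|R|\le m-3\alpha n/4$. The set $S$ of indices outside $R\cup J$ therefore has size at least $\alpha n/2$. By the maximality of $R$, for each $s\in S$ there is a non-zero $p_s\in\cO_H$ with
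\begin{equation}\label{eq:ps}
p_sAe_s\in A\cO_H^R+W_0 .
\end{equation}

For $0\ne p\in\cO_H$, call a set $X\subset J$ \emph{$p$-free} if no non-zero $y\in\Delta^X$ has $py\in A\cO_{2H}^R+W_0$. This notion depends only on the columns of $A$ indexed by $R$. Call the block $J$ \emph{bad} if for every such $p$ there is a $p$-free set $X_p$ of size at least $\eps n/\nu$.

To bound the probability that $J$ is bad, fix candidates for $R$ and $(p_s)_{s\in S}$, with $|S|\ge\alpha n/2$. There are $e^{O(n\log n)}$ of these. Condition on the columns indexed by $R$, and choose the sets $X_p$ if they exist. Then condition on all entries except those in the positions $(i,s)$ with $s\in S$, $i\in X_{p_s}$, and their transposes. None of these positions lies in a row or column of $R$. For each $s\in S$, at most one completion of column $s$ satisfies \eqref{eq:ps}, because $X_{p_s}$ is $p_s$-free. By $(*)$,
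\[
\Pro(J\text{ is bad})\le e^{O(n\log n)}\rho^{\alpha\eps n^2/(2\nu)} .
\]

Suppose that no block is bad. For each block $J$ there are then $p_J$ and a maximal $p_J$-free set $X_J$ with $|X_J|<\eps n/\nu$. Put
\[
X=\bigcup_JX_J,\qquad q=q_0\prod_J|\Nm_{\K/\Q}\,p_J| .
\]
For $i\in J\setminus X_J$, maximality gives $y\in\Delta^{X_J\cup\{i\}}$, with $i$th coordinate $a\ne0$, such that $p_Jy\in A\cO_{2H}^m+W_0$. Multiplying by $q/(ap_J)\in\cO$ gives the required relation. All quantities in it are bounded by a power of $n$ which depends on $\alpha$ but not on $\eps$.
\end{proof}

We now prove Theorem \ref{thm:strong}. We may assume that $\delta<1$, and by a union bound we may fix the index set of $A$. Put $\alpha=\delta/(2\log|\Omega|)$, take $L$ from Lemma \ref{lem:relations}, and let $\eps$ be small in terms of $L$ and $\theta$. As $|\mathcal W|=e^{o(n^2)}$, outside a negligible event the conclusion of Lemma \ref{lem:relations} holds for every $W_0\in\mathcal W$ which satisfies its hypothesis.

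Suppose that a full trap of order at most $k$ catches the columns of $A$, and that the set $Z$ of caught vectors has more than $e^{\delta n}$ elements. Let $V$ be a $\Q$-subspace minimizing $\ell^*(V)-2\dim V\log\log n$. Comparison with the zero space gives $\ell^*(V)=O(n\log\log n)$. By minimality, the projection of $U$ orthogonal to $V$, in the norm $\|\cdot\|$, satisfies the hypothesis of \eqref{eq:RS} with $\gamma=\log^2n$. The vectors of $Z$ have norm $O(\sqrt n)$, so $Z$ meets $e^{o(n)}$ cosets of $V$.

Let $W=\sum_a\zeta_aV$ be the $\K$-span of $V$. We have $\ell^*(\zeta_aV)\le\ell^*(V)+O(n)$, so by \eqref{eq:submod},
\[
\ell(W)\le\ell^*(W)=O(n\log\log n).
\]
Take $W_0$ from Lemma \ref{lem:cover}. Two points of $Z$ in the same coset of $W$ differ by an element of $W\cap\Delta^m$. So $Z$ meets $e^{o(n)}$ cosets of $W_0$, and one of these contains at least $e^{\delta n/2}$ points of $Z$. An affine $\K$-subspace of dimension $d$ contains at most $|\Omega|^d$ points of $\Omega^m$. Hence $W_0$ contains at least $\alpha n$ independent vectors of $\Delta^m$.

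We therefore have the relations of Lemma \ref{lem:relations}. Since the columns of $A$ are caught, $y_i=Au_i$ lies in $U$ and $\|y_i\|\le n^{L+2}$. The $f_i$ lie in $W_0$, which has dimension $o(n)$ modulo $W$. By Lemma \ref{lem:weight} the weight of the trap is at most
\[
O(n\log\log n)+O_L\big((\eps n+k+o(n))\log n\big),
\]
which is less than $\theta n\log n$ by the choice of $\eps$. \qed

\section{Proof of Lemmas \ref{lem:tail} and \ref{lem:few}}\label{sec:hard}

We first show that a column of large defect is caught by one of a limited number of traps. Fix $A$ of order $m\ge n/2$, and $t\le k$. We may assume that $\corank A\le\min(1,t-1)$, since otherwise no triple $(A,x,t)$ is admissible.

Let $\fd=\prod_\fp\fp^{\operatorname{ord}_\fp d_{t,\fp}}$ be the $t$th elementary divisor of $A$. At least $t/2$ of the first $t$ elementary divisors are non-zero, and they are multiples of $\fd$. The product of all the non-zero elementary divisors divides a non-zero minor of $A$. Hence $\log\Nm\fd=O(n\log n/t)$. Let $\tau$ count divisors. We have $\tau(\fd)\le\tau(\Nm\fd)^D$, and the classical divisor bound gives $\log\tau(a)=O(\log M/\log\log M)$ for positive integers $a\le M$. As $n/t\ge n^{0.1}/2$, it follows that
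\begin{equation}\label{eq:divisors}
\tau(\fd)\le e^{O(n/t)} .
\end{equation}

For a divisor $\fg$ of $\fd$, put
\[
U_\fg=\{y\in\cO^m:(P_\fp y)_i\in\fg\cO_\fp\text{ for all }i\le t\text{ and all }\fp\mid\fg\}.
\]
By the Chinese remainder theorem $\cO^m/U_\fg\cong(\cO/\fg)^t$. So $(U_\fg,0)$ is a trap of order $t$ and weight $t\log\Nm\fg$. By \eqref{eq:smith} it catches the columns of $A$.

For an embedding $\sigma$ and $b>0$, let $Y$ consist of the first $t$ rows of $P_\sigma$, and put $T_{\sigma,b}\,y=e^bY\sigma(y)$. The trap $(\cO^m,T_{\sigma,b})$ has order $t$, and catches the columns of $A$ if $s_{t,\sigma}\le e^{-b}$. Restricting to the coordinates of $\zeta_1$ and using the concavity of $\log\det$, we see that its weight is at least
\[
\tfrac12\log\det\big(I+e^{2b}\operatorname{Re}(Y^*Y)\big)\ge\tfrac12\log\det(I+e^{2b}Y^*Y)\ge tb .
\]
We form the same traps with $P'_v$ in place of $P_v$.

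Suppose that $\beta_t(A,x)\ge(2D+2)b>0$. Then one of the following holds, for $P$ or for $P'$.
\begin{itemize}
\item[(i)] $\sum_\fp\log(1/a_\fp)\ge b$. Then $x$ is caught by $(U_\fg,0)$ for some $\fg\mid\fd$ with $\log\Nm\fg\ge b$.
\item[(ii)] $a_\sigma\le e^{-b}$ for some $\sigma$. Then $s_{t,\sigma}\le e^{-b}$, and $x$ is caught by $(\cO^m,T_{\sigma,b})$.
\end{itemize}
In either case the trap catches all columns of $[A\,|\,x]$. This matrix has rank $m$, so the trap is full.

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Put $t=s-1$ and $Y_s=\beta_t(A_s,x_s)/\log n$. Let $y>0$. If $Y_s\ge y$, then by (i), (ii) and \eqref{eq:divisors}, $x_s$ is caught by one of $e^{O(n/t)}$ full traps determined by $A_s$ and $y$. Each of them has weight at least $ty\log n/(2D+2)$. By Theorem \ref{thm:weak} and $(*)$, each catches $x_s$ with conditional probability at most $\rho^{cty-t}$. So there are constants $c_1,C_1>0$, independent of $t_0$, such that
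\[
\Pro(Y_s\ge y\mid A_s)\le e^{-c_1t(y-y_t)},\qquad y_t=C_1(n/t^2+1).
\]

Put $\lambda=c_1t_0/2$. For $t\ge t_0$ this tail bound gives $\E(e^{\lambda Y_s}\mid A_s)\le2e^{\lambda y_t}$. The variables $Y_{s+1},\dots,Y_k$ are determined by $A_s$, so these estimates can be multiplied. Also $\sum_{t_0\le t<k}y_t=O(n/t_0+k)\le\eps n/2$ when $t_0$ is large. By Markov's inequality,
\[
\Pro\Big(\sum_{s>t_0}Y_s\ge\eps n\Big)\le2^ke^{-c_1t_0\eps n/4},
\]
which is at most $e^{-Cn}$ when $t_0$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:few}]
We may assume that $\delta<1$. Put $b=\theta\Theta/(2D+2)$. The ideal $\fd$ has $e^{O(n)}$ divisors, while each prime power dividing it has $O(n\log n)$. So we can write $\fd=\fd_1\cdots\fd_\nu$ with $\nu=O(1/\delta)$, where the factors are pairwise coprime and each has at most $e^{\delta n/3}$ divisors.

In case (i), one of the ideals $\fg'=\gcd(\fg,\fd_j)$ has $\log\Nm\fg'\ge b/\nu$. Since $U_{\fg'}\supset U_\fg$, the trap $(U_{\fg'},0)$ is also full and catches $x$. Hence every $x$ with $\beta_t(A,x)\ge\theta\Theta$ is caught by one of $O(\nu e^{\delta n/3})$ full traps. Each of them catches the columns of $A$ and has weight at least $b/\nu\ge\theta'n\log n$, for a constant $\theta'>0$. By Theorem \ref{thm:strong}, outside a negligible event each catches at most $e^{\delta n/3}$ vectors, and the lemma follows.
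\end{proof}

\section{More general results}\label{sec:general}

\subsection*{Higher corank}
The same lemmas give the optimal rate for every fixed corank.

\begin{theorem}\label{thm:corank}
Under the hypotheses of Theorem \ref{thm:main}, for every fixed $r\ge1$,
\[
\Pro(\corank Q_n\ge r)\le(\rho+o(1))^{rn}.
\]
\end{theorem}

The rate is attained by coupling $r$ disjoint pairs of rows as in Remark \ref{rem:sharp}, in the columns outside these pairs. In the proof we use two facts which hold place by place. If $M'$ is a submatrix of a submatrix $M$ of $Q_n$, then, whenever the heights are defined,
\begin{equation}\label{eq:mono}
h_l(M')\le h_l(M),\qquad h_{l+1}(M)\le h_l(M)+O(\log n).
\end{equation}

\begin{lemma}\label{lem:lowheight}
Fix $j\ge1$ and $\gamma<1/3$. Let $A$ be the principal submatrix on a fixed set of $m=n-O(k)$ indices. The probability that $\corank A\le1$ and $h_{m-j}(A)\le\gamma\Theta$ is at most $(\rho+o(1))^{jn}$.
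\end{lemma}

\begin{proof}
We induct on $j$, and may assume that $Q_n$ is typical. A symmetric matrix of corank one becomes non-singular when a suitable index is deleted. So, as in the proof of Lemma \ref{lem:chain}, there is a proper chain $A=A_j\supset\dots\supset A_k$. We fix its index sets, at the cost of a factor $e^{o(n)}$. If $j=1$ and $A_2$ is singular, we apply Theorem \ref{thm:main} to $A_2$, which inherits the conditional $\rho$-property. Otherwise \eqref{eq:step} holds for all $j<s\le k$.

Put $\eps=(1/3-\gamma)/3$, so that $\sum_{s>j}b_s\ge(3\eps-o(1))\Theta$. Apply Lemma \ref{lem:tail} with $C=j\log(1/\rho)$ and $t_0>j$. Outside an event of probability at most $\rho^{jn}$, some $s$ with $j<s\le t_0$ has $b_s\ge\eps\Theta/t_0$. Take the least such $s$. By Lemma \ref{lem:few} and $(*)$, apart from a negligible event, a defect of this size has probability at most $(\rho+o(1))^n$ given $A_s$. This settles the case $j=1$.

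If $j\ge2$, then \eqref{eq:mono}, \eqref{eq:step} and the minimality of $s$ give
\[
h_{m_s-(j-1)}(A_s)\le h_{m_s-(s-2)}(A_s)+O(\log n)\le\eta_{s-1}+O(\log n)\le(\gamma+2\eps)\Theta .
\]
Also $\corank A_s\le1$. These conditions concern $A_s$ alone, and by induction they hold with probability at most $(\rho+o(1))^{(j-1)n}$. Multiplying the two bounds and summing over $s$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corank}]
Let $M$ be obtained from a non-singular principal submatrix $A$ of order $m$ by appending at most $r$ columns from $\Omega^m$. Choose isometries with $P_vMP_v'^{\,T}=[\diag(d_{i,v})\,|\,0]$, ordered as in \eqref{eq:smith}, and put $\beta_t(M,x)=\sum_v\log^+(1/a_v)$. The proof of \eqref{eq:grow1} applies to $M$ without change. So does the proof of Lemma \ref{lem:few}: the traps built from $P_v$ catch the columns of $M$, hence those of $A$, and Theorem \ref{thm:strong} covers all such traps at once.

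Suppose that $Q_n$ is typical and has corank at least $r$. Choose a non-singular principal submatrix $A$ of order $m=\rank Q_n>n-k_0$, and $r$ further indices. There are $e^{o(n)}$ such choices. Let $B$ be $A$ with the $r$ corresponding columns appended. By Lemma \ref{lem:half}, $h_m(B)\le\Theta/4+O(n)$.

Let $j\le r$ be largest with $h_{m-j}(A)\le0.3\,\Theta$. It exists because $h_m(A)=0$. By Lemma \ref{lem:lowheight}, a given value of $j$ occurs with probability at most $(\rho+o(1))^{jn}$, so we may assume that $j<r$.

Start with $M=A$ and $t=j+1$, and append the $r$ columns in turn. Call a column $x$ \emph{costly} if $\beta_t(M,x)\ge\Theta/(100r)$, and decrease $t$ by one after each column which is not costly. By \eqref{eq:grow1} and \eqref{eq:mono}, $h_{m-t}(M)\ge0.29\,\Theta$ throughout. In view of the bound on $h_m(B)$, the parameter $t$ cannot reach $0$. So at least $r-j$ columns are costly. Apart from a negligible event, a column is costly with probability at most $(\rho+o(1))^n$ given $A$ and the earlier columns. The total probability is therefore at most $(\rho+o(1))^{jn+(r-j)n}$.
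\end{proof}

\subsection*{Random graphs}
Theorem \ref{thm:main} applies to any Gibbs measure on graphs whose energy has bounded differences.

\begin{corollary}
Fix $b\ge0$. Let a graph $G$ on $n$ labelled vertices be chosen with probability proportional to $e^{-\mathcal H(G)}$, where adding or removing one edge changes $\mathcal H$ by at most $b$. Then the adjacency matrix of $G$ is singular with probability at most $(1+e^{-b}+o(1))^{-n}$.
\end{corollary}

\begin{proof}
Given all other pairs, the odds that a pair is an edge lie between $e^{-b}$ and $e^b$. So the conditional $\rho$-property holds with $\rho=1/(1+e^{-b})$.
\end{proof}

In an exponential random graph model, $\mathcal H$ is $n^2$ times a fixed linear combination of homomorphism densities. One edge changes each density by $O(n^{-2})$, so the corollary applies for all values of the parameters, including those at low temperature.

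\section{Open questions}\label{sec:open}

Theorem \ref{thm:main} determines the worst exponential rate over all laws with the conditional $\rho$-property. A particular law may have a smaller rate, as biased signs do \cite{OAI2}. The theorem also leaves a factor $e^{o(n)}$ undetermined. For non-symmetric matrices with independent uniform entries, the corresponding factor was found by Hu, Song and Wu \cite{HSW}.

\begin{question}
Under the hypotheses of Theorem \ref{thm:main}, is the singularity probability $O(n^2\rho^n)$?
\end{question}

Our use of $(*)$ conditions on entries which come both earlier and later in the natural order of exposure.

\begin{question}
Does Theorem \ref{thm:main} remain true if each entry has the $\rho$-property only given the entries which precede it, column by column?
\end{question}

Finally, the example of Remark \ref{rem:gram} relies on dependence, while our constants depend on the degree and the size of the elements of $\Omega$. For unrestricted independent entries we do not improve on \cite{LYY}.

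\begin{question}
If the entries are independent real random variables with the $\rho$-property, and are otherwise arbitrary, is $Q_n$ singular with probability at most $(\rho+o(1))^n$?
\end{question}

\end{document}
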